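\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hn}[1]{\|#1\|_{\mathsf{H}}}

\begin{document}

\title{A reflexive commutative Banach algebra\\ without closed ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A commutative Hilbertian Frobenius algebra is the orthogonal sum of its annihilator and of one-dimensional ideals. This note shows that reflexivity and a non-degenerate associative form, the classical counterparts of these hypotheses, do not guarantee a single non-trivial closed ideal. We construct an infinite-dimensional, singly generated, commutative radical Banach algebra which is reflexive and in which every non-zero principal ideal is dense. The closed ideal problem therefore has a negative answer even for reflexive algebras, and compactness cannot be replaced by weak compactness in Lomonosov's criterion for the existence of a closed ideal. In the opposite direction we show that on a Hilbert space a commutative associative coisometric multiplication automatically satisfies the Frobenius relation, and so is semisimple.
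\end{abstract}

\section*{Introduction}

The structure of a commutative Frobenius algebra on a Hilbert space is read off from its closed ideals. When the Hilbert adjoint of the multiplication is a bimodule map, Poinsot~\cite{Poinsot} proved that the Jacobson radical is the annihilator and that its orthogonal complement is an orthogonal sum of one-dimensional ideals. This extends the description of orthogonal bases in~\cite{CPV}, answers a question of Abramsky and Heunen~\cite{AH}, and identifies these algebras with the commutative $H^*$-algebras of Ambrose~\cite{Ambrose}.

How much of this is forced by duality alone? The older definition of a Frobenius algebra asks only for a non-degenerate associative bilinear form, and the natural setting for a duality between ideals and their annihilators is that of reflexive spaces. The least one could hope for is that a reflexive commutative Banach algebra of dimension greater than one has a closed ideal other than zero and itself. We show that this fails.

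Without reflexivity, the question is the \emph{closed ideal problem}. It is studied at length by Esterle~\cite{Esterle}, and Read~\cite{Read05} presents it as the Banach algebraists' counterpart of the invariant subspace problem. Algebras without closed ideals were found among complete locally convex algebras~\cite{Atzmon} and among incomplete normed algebras~\cite{Read05}. We know of no published Banach example, reflexive or not. On the positive side, Lomonosov's theorem~\cite{Lomonosov} provides a non-trivial closed ideal as soon as some non-zero multiplication operator is compact. In a reflexive algebra all of them are weakly compact.

For single operators reflexivity was for a long time the main barrier. The operators without invariant subspaces of Enflo~\cite{Enflo} and Read~\cite{Read84} act on non-reflexive spaces, and the role of this assumption is analyzed in~\cite{GR}. Counterexamples on Hilbert space~\cite{Claude,Badea} and on reflexive $L^p$ spaces~\cite{Lp} appeared only recently. They do not settle the problem for algebras, where each vector must itself act on the space, with an operator norm controlled by its norm as a vector.

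The results of this note are the following.
\begin{enumerate}
\item There is an infinite-dimensional, singly generated, commutative radical Banach algebra $R$ which is reflexive and has no non-trivial closed ideal (Theorem~\ref{thm:main}). Every non-zero continuous functional $\phi$ on $R$ gives a non-degenerate associative form $(f,g)\mapsto\phi(fg)$.
\item A commutative semigroup in the category of Hilbert spaces whose multiplication is a coisometry satisfies the Frobenius relation (Theorem~\ref{thm:special}). Hence the special Hilbertian algebras, which are treated in~\cite{Poinsot2019} and~\cite[Section~3]{Poinsot} with a possibly non-zero radical, are all semisimple.
\end{enumerate}

The first result is the main one. Its proof starts with a new product on the intersection of the spaces $L^q$, $q<\infty$, over a probability space. This product obeys H\"older's inequality and allows approximate division by any non-zero function. It loses integrability just as the pointwise product does, so the estimates give an algebra norm only for the non-reflexive exponent $q=\infty$. But products of many factors are extremely small. We use this to renorm each $L^{2^k}$ in such a way that the $\ell^2$-sum of all the new norms is submultiplicative, and so that approximate division still holds for that sum.

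Several ingredients have a history. The repeated doubling of nilpotent blocks should be compared with the coupled-block construction of~\cite{Claude,Badea}. No priority is claimed for that device, although no result of those papers is used. Bounding the multipliers u\-ni\-form\-ly on balls goes back to Enflo~\cite{Enflo}. The intersection of the $L^q$ spaces, with its pointwise product, is the algebra of Arens~\cite{Arens}, and producing a reflexive space as the diagonal of an $\ell^2$-sum is an idea of Davis, Figiel, Johnson and Pe\l czy\'nski~\cite{DFJP}.

The paper is organized as follows.

Section~\ref{sec:prelim} fixes the terminology and introduces H\"older norms.

Section~\ref{sec:doubling} contains the finite-dimensional step, a deformation of two copies of a nilpotent algebra in which one copy divides the other.

In Section~\ref{sec:product} this step is iterated, and approximate division is proved.

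Section~\ref{sec:reflexive} is devoted to the reflexive norm and to the main theorem, some consequences of which are drawn in Section~\ref{sec:cons}.

Section~\ref{sec:epilogue} returns to Hilbert spaces and proves the second result.

\section{Preliminaries}\label{sec:prelim}

\subsection{Terminology}

\begin{enumerate}
\item Algebras are complex, associative and commutative. They are not assumed to have a unit.
\item An ideal of $A$ is \emph{non-trivial} when it differs from $(0)$ and from $A$.
\item A Banach algebra is \emph{radical} when it has no non-zero character. It is \emph{generated by} $t$ when the polynomials in $t$ without constant term are dense in it.
\item If $\mu$ is an associative product, then $\mu^{(j)}$ denotes the $j$-linear map which multiplies $j$ elements.
\end{enumerate}

\subsection{H\"older norms}

A \emph{weighted set} is a finite set $B$ with a measure of total mass at most one for which every point has positive mass. The corresponding $L^q$ norm on $\C^B$ is written $\|\cdot\|_q$. If $w$ is the smallest mass of a point, then
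\[
w\|u\|_\infty\leq\|u\|_q\leq\|u\|_\infty\qquad(1\leq q\leq\infty).
\]
The \emph{H\"older norm} $\hn{\phi}$ of a $j$-linear map $\phi\colon(\C^B)^j\to\C^B$ is the least constant $C$ such that
\[
\|\phi(u_1,\dots,u_j)\|_r\leq C\,\|u_1\|_{r_1}\cdots\|u_j\|_{r_j}
\]
for all $u_1,\dots,u_j$ and all $r,r_1,\dots,r_j\in[1,\infty]$ with $1/r=\sum_i1/r_i$. By the preceding inequalities it is finite. It is thus a norm on the finite-dimensional space of $j$-linear maps.

Let $(\Omega,P)$ be a probability space and let $S=(B\times\Omega)\sqcup S'$ be a measure space in which $B\times\Omega$ carries the product measure. The \emph{fibre} at $\omega\in\Omega$ of a measurable function $f$ on $S$ is $f(\omega):=f(\cdot,\omega)\in\C^B$. The \emph{fibrewise extension} $\widetilde\phi$ of $\phi$ is defined as follows: $\widetilde\phi(f_1,\dots,f_j)$ has fibres $\phi(f_1(\omega),\dots,f_j(\omega))$ and vanishes on $S'$.

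\begin{lemma}\label{lem:holder}
If $r,r_1,\dots,r_j\in[1,\infty]$ and $1/r=\sum_i1/r_i$, then
\[
\|\widetilde\phi(f_1,\dots,f_j)\|_r\leq\hn{\phi}\,\|f_1\|_{r_1}\cdots\|f_j\|_{r_j}.
\]
\end{lemma}
\begin{proof}
The left-hand side is the $L^r(\Omega)$ norm of $\omega\mapsto\|\phi(f_1(\omega),\dots,f_j(\omega))\|_r$. This function is at most $\hn{\phi}\prod_i\|f_i(\omega)\|_{r_i}$, and H\"older's inequality on $\Omega$ concludes.
\end{proof}

\section{Doubling a nilpotent algebra}\label{sec:doubling}

A \emph{block} of dimension $d\geq1$ is an algebra $M$ with an element $x$, its \emph{generator}, such that $x,x^2,\dots,x^d$ is a basis of $M$ and $x^{d+1}=0$.

\begin{lemma}\label{lem:doubling}
Let $M$ be a block of dimension $d$ with generator $x$, let $V$ be a vector space of dimension $d^2$, and let $M':=M\oplus M\oplus V$. There are products $\mu^\kappa$ on $M'$, $0<\kappa<1$, with the following properties.
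\begin{enumerate}
\item $(M',\mu^\kappa)$ is a block with generator $(x,x,0)$.
\item As $\kappa\to0$, $\mu^\kappa$ converges to the product
\[
\big((u,v,z),(u',v',z')\big)\longmapsto(uu',vv',0).
\]
\item If $a=(u,v,z)$ with $u\neq0$, and if $y\in M$, then there is $p\in M'$ such that $\mu^\kappa(p,a)=(0,y,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $N:=d+1$. For $1\leq i,j\leq d$ let $e_{i,0}:=(x^i,0,0)$ and $e_{0,j}:=(0,x^j,0)$, and let the $e_{i,j}$ form a basis of $V$. The map $(i,j)\mapsto i+Nj$ is a bijection from $\{0,\dots,d\}^2\setminus\{(0,0)\}$ onto $\{1,\dots,N^2-1\}$. So
\[
e_{i,j}\longmapsto\kappa^{-ij-N^2j}\,Y^{i+Nj}
\]
identifies the vector space $M'$ with the algebra $Y\C[Y]/(Y^{N^2})$. Let $\mu^\kappa$ be the product obtained in this way.
\begin{enumerate}
\item The element $(x,x,0)$ corresponds to $Y+\kappa^{-N^2}Y^N$. Its $m$-th power is $Y^m$ plus terms of higher degree, so it is a generator.

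\item By convention $e_{i,j}:=0$ when $j>d$. If $i+i'\leq d$, then
\[
\mu^\kappa(e_{i,j},e_{i',j'})=\kappa^{ij'+i'j}\,e_{i+i',\,j+j'}.
\]
Since neither index is $(0,0)$, the exponent vanishes exactly when $j=j'=0$ or $i=i'=0$. If $i+i'\geq N$, then
\[
\mu^\kappa(e_{i,j},e_{i',j'})=\kappa^{s}\,e_{i+i'-N,\,j+j'+1},\qquad s\geq N^2-ij-i'j'.
\]
This is zero unless $j+j'<d$, and in that case $ij+i'j'<d^2$, so that $s>0$. Therefore the only products of basis vectors which survive in the limit are $e_{i,0}e_{i',0}=e_{i+i',0}$ for $i+i'\leq d$, and $e_{0,j}e_{0,j'}=e_{0,j+j'}$.

\item As $u\neq0$, the element $a$ is $Y^i$ times a unit of $\C[Y]/(Y^{N^2})$, for some $1\leq i\leq d$. Its multiples by elements of $M'$ thus fill the span of the $Y^m$, $m>i$. The element $(0,y,0)$ lies in the span of the $Y^m$, $m\geq N$.\qedhere
\end{enumerate}
\end{proof}

\section{A product on an intersection of $L^q$ spaces}\label{sec:product}

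\subsection{The probability space}

Fix a sequence $(\beta_n)_{n\geq1}$ in $\{\frac12,\frac13,\frac14,\dots\}$ which takes each of these values infinitely often. Let $B_0=F_0$ be a single point of mass $\frac12$. For $n\geq1$ let
\[
B_n:=(B_{n-1}\times\{0,1\})\sqcup F_n.
\]
Here the points $0$ and $1$ have masses $\beta_n$ and $1-\beta_n$, and $F_n$ consists of $|B_{n-1}|^2$ points of equal mass and of total mass $2^{-n-1}$. Accordingly the elements of $\C^{B_n}$ are triples $(u,v,z)$, where $u,v\in\C^{B_{n-1}}$ are the restrictions to $B_{n-1}\times\{0\}$ and $B_{n-1}\times\{1\}$, and $z\in\C^{F_n}$. We have
\begin{equation}\label{eq:pyth}
\|(u,v,z)\|_2^2=\beta_n\|u\|_2^2+(1-\beta_n)\|v\|_2^2+\|z\|_2^2.
\end{equation}

Let $\Omega_n:=\prod_{m>n}\{0,1\}$, with the product probability $P$ for which the $m$-th coordinate is $0$ with probability $\beta_m$. Then
\[
S:=\bigsqcup_{m\geq0}F_m\times\Omega_m
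\]
is a probability space. Since $\Omega_{n-1}=\{0,1\}\times\Omega_n$, an induction gives for each $n$ a decomposition
\[
S=(B_n\times\Omega_n)\sqcup S_n',\qquad S'_n:=\bigsqcup_{m>n}F_m\times\Omega_m.
\]
We speak of fibres and fibrewise extensions \emph{at level $n$} when this decomposition is used. Write $L^q:=L^q(S)$ and $\LL:=\bigcap_{q<\infty}L^q$.

Let $E_n\subseteq L^\infty$ be the space of functions which vanish on $S_n'$ and whose fibre at level $n$ does not depend on $\omega$. We identify $E_n$ with $\C^{B_n}$. The inclusion $E_{n-1}\subseteq E_n$ then reads $y\mapsto(y,y,0)$. Put $E:=\bigcup_nE_n$.

By martingale convergence, every $f\in L^\infty$ is the limit, in all the $L^q$ with $q<\infty$, of a sequence in $E$ bounded by $\|f\|_\infty$. In particular $E$ is dense in $L^2$. Finally let $t\in E_0$ be the indicator function of $B_0\times\Omega_0$.

\subsection{The choice of the products}

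The following absolute constants are used throughout, for integers $j,k\geq1$:
\[
c_j:=2^{1-j^3},\qquad \Gamma_k:=\max_{j\geq1}\,c_j\,2^{j(j+k)}.
\]
Observe that $c_1=1$, that $c_j\leq 1$, and that the $\Gamma_k$ are finite, increasing and at least one.

For $n\geq1$ consider the compact set
\[
\mathcal{K}_n:=\{\,a=(u,v,z)\in\C^{B_n}\colon\|u\|_2\geq1/n,\ \|a\|_2\leq n\,\}.
\]
Given a product $\mu_{n-1}$ on $\C^{B_{n-1}}$, let $\mu_{n-1}^+$ be the product on $\C^{B_n}$ which sends $((u,v,z),(u',v',z'))$ to $(\mu_{n-1}(u,u'),\mu_{n-1}(v,v'),0)$.

\begin{proposition}\label{prop:tower}
There are products $\mu_n$ on $E_n$, numbers $K_n\geq1$ and integers $k_n\geq1$, for $n\geq0$, such that $(E_n,\mu_n)$ is a block with generator $t$ and the following hold.
\begin{enumerate}
\item[(a)] $\hn{\mu_n^{(j)}}<c_j$ for all $j\geq2$.
\item[(b)] $\displaystyle\delta_n:=\sum_{m>n}\hn{\mu_m-\mu_{m-1}^+}\leq\frac{2^{-n}}{K_n\Gamma_{k_n}}$.
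\end{enumerate}
Moreover, for $n\geq1$:
\begin{enumerate}
\item[(c)] There is a finite set $\Pi_n\subseteq E_n$, bounded by $K_n$ in the norm $\|\cdot\|_\infty$, such that for all $a\in\mathcal{K}_n$ and all $y\in E_{n-1}$ with $\|y\|_\infty\leq1$, some $p\in\Pi_n$ satisfies $\|\mu_n(p,a)-(0,y,0)\|_\infty<1/n$.
\item[(d)] Each $y\in E_n$ with $\|y\|_\infty\leq1$ is a finite sum $\sum_{j\geq1}\lambda_jt_{n,j}$ with $\sum_jj|\lambda_j|\leq K_n$, where $t_{n,j}$ is the $j$-th power of $t$ for $\mu_n$.
\item[(e)] $2^{-k_n}K_n\leq1/n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with $\mu_0=0$ and $K_0=k_0=1$. Suppose that $\mu_m$, $K_m$ and $k_m$ have been chosen for $m<n$. Apply Lemma~\ref{lem:doubling} to $(E_{n-1},\mu_{n-1})$ with $V=\C^{F_n}$. This gives blocks $(E_n,\mu^\kappa)$ with generator $(t,t,0)=t$, and $\mu^\kappa\to\mu_{n-1}^+$ as $\kappa\to0$.

The $j$-fold product of $\mu_{n-1}^+$ is the fibrewise extension of $\mu_{n-1}^{(j)}$ to $B_n$. By Lemma~\ref{lem:holder} its H\"older norm is less than $c_j$. The $j$-fold product of $\mu^\kappa$ vanishes for $j>|B_n|$, so (a) imposes only finitely many open conditions on $\mu^\kappa$, all satisfied in the limit. We may therefore take $\mu_n:=\mu^\kappa$ with $\kappa$ so small that (a) holds and
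\[
\hn{\mu_n-\mu_{n-1}^+}\leq2^{-n}\min_{m<n}\frac{1}{K_m\Gamma_{k_m}}.
\]
These inequalities, for all $n$, imply (b).

The pairs $(a,y)$ considered in (c) form a compact set. For each of them Lemma~\ref{lem:doubling} provides $p$ with $\mu_n(p,a)=(0,y,0)$, and this $p$ satisfies the strict inequality of (c) on a neighbourhood of the pair. A finite subcover yields $\Pi_n$. Now choose $K_n$ large enough for (c) and (d), which is possible because $t$ generates the finite-dimensional algebra $(E_n,\mu_n)$. Lastly choose $k_n$ so that (e) holds.
\end{proof}

\subsection{The limit product}

Let $\widetilde\mu_n$ be the fibrewise extension of $\mu_n$ at level $n$. It is a commutative and associative product on $\LL$, and its restriction to $E_n$ is $\mu_n$. The fibrewise extension of $\mu_{n-1}^+$ at level $n$ is $\widetilde\mu_{n-1}$. By Lemma~\ref{lem:holder} and (b), the limit
\[
f*g:=\lim_n\widetilde\mu_n(f,g)\qquad(f,g\in\LL)
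\]
therefore exists in every $L^q$ with $q<\infty$, and
\begin{equation}\label{eq:close}
\|f*g-\widetilde\mu_n(f,g)\|_q\leq\delta_n\|f\|_\infty\|g\|_q\qquad(f\in L^\infty,\ g\in\LL,\ 1\leq q\leq\infty).
\end{equation}

\begin{lemma}\label{lem:limit}
$(\LL,*)$ is a commutative and associative algebra. If $f_1,\dots,f_j\in\LL$ and $r,r_1,\dots,r_j\in[1,\infty]$ satisfy $1/r=\sum_i1/r_i$, then
\begin{equation}\label{eq:small}
\|f_1*\cdots*f_j\|_r\leq c_j\,\|f_1\|_{r_1}\cdots\|f_j\|_{r_j}.
\end{equation}
In particular $L^\infty$ is a subalgebra.
\end{lemma}
\begin{proof}
By (a) and Lemma~\ref{lem:holder}, the $\widetilde\mu_n$ are uniformly bounded from $L^{2q}\times L^{2q}$ to $L^q$. So if $g_n\to g$ in every $L^q$, $q<\infty$, then $\widetilde\mu_n(f,g_n)\to f*g$ in the same sense. By induction every iterated product for $\widetilde\mu_n$ converges to the corresponding iterated product for $*$. Commutativity and associativity thus pass to the limit. So does \eqref{eq:small}, which holds for each $\widetilde\mu_n$ by (a) and Lemma~\ref{lem:holder}; when $r=\infty$, use a subsequence converging almost everywhere.
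\end{proof}

\subsection{Approximate division}

The point of the next statement is that the bound on $p$ does not depend on $f$. It was fixed before the products of level greater than $n$ were chosen.

\begin{proposition}\label{prop:division}
Let $f\in\LL$ be non-zero, let $y\in E$ with $\|y\|_\infty\leq1$, and let $\beta\in\{\frac12,\frac13,\dots\}$. For every sufficiently large $n$ with $\beta_n=\beta$ there is $p\in L^\infty$ such that $\|p\|_\infty\leq K_n$ and
\[
\|p*f-y\|_q\leq(2\beta)^{1/q}+\frac1n+K_n\delta_n\|f\|_q\qquad(1\leq q<\infty).
\]
\end{proposition}
\begin{proof}
Put $\rho:=\|f\|_2>0$ and choose $g\in E$ with $\|f-g\|_2\leq\beta\rho/8$, so that $\|g\|_2\geq\rho/2$. Let $n$ satisfy $\beta_n=\beta$ and be so large that
\[
g,y\in E_{n-1},\qquad 1/n\leq\rho/4,\qquad \rho^2/n^2\leq\beta/2.
\]
Write $f(\omega)=(u(\omega),v(\omega),z(\omega))$ for the fibres of $f$ at level $n$, and let
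\[
G:=\{\,\omega\in\Omega_n\colon f(\omega)\in\mathcal{K}_n\,\}.
\]

We first show that $P(\Omega_n\setminus G)\leq\beta$. All the fibres of $g$ at level $n$ equal $(g,g,0)$, so \eqref{eq:pyth} gives
\[
\beta\int_{\Omega_n}\|u(\omega)-g\|_2^2\,dP(\omega)\leq\|f-g\|_2^2\leq\frac{\beta^2\rho^2}{64}.
\]
If $\|u(\omega)\|_2<1/n$, then $\|u(\omega)-g\|_2\geq\rho/4$. By Chebyshev's inequality this happens with probability at most $\beta/4$. Likewise $\|f(\omega)\|_2>n$ with probability at most $\rho^2/n^2\leq\beta/2$. The claim follows.

Enumerate $\Pi_n$. For $\omega\in G$ let $p(\omega)$ be the first element of $\Pi_n$ such that
\[
\|\mu_n(p(\omega),f(\omega))-(0,y,0)\|_\infty<1/n,
\]
which exists by (c). Let $p(\omega):=0$ for $\omega\notin G$, and let $p$ vanish on $S_n'$. This defines a measurable function $p$ with $\|p\|_\infty\leq K_n$.

Consider $h:=\widetilde\mu_n(p,f)-y$, which vanishes on $S'_n$. The fibres of $y$ equal $(y,y,0)$. Hence the fibre of $h$ is uniformly within $1/n$ of $(-y,0,0)$ when $\omega\in G$, and equals $(-y,-y,0)$ otherwise. It follows that $|h|\leq1/n+\mathbf{1}_D$, where
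\[
D:=(B_{n-1}\times\{0\}\times\Omega_n)\cup\big(B_n\times(\Omega_n\setminus G)\big)
\]
has measure at most $2\beta$. Thus $\|h\|_q\leq1/n+(2\beta)^{1/q}$, and \eqref{eq:close} completes the proof.
\end{proof}

\section{The reflexive algebra}\label{sec:reflexive}

\subsection{A scale of norms}

Let $k\geq1$. A \emph{$k$-monomial} consists of functions $f_1,\dots,f_j\in\LL$, with $j\geq1$, together with finite exponents $r_1,\dots,r_j\geq1$ such that $\sum_i1/r_i\leq2^{-k}$. Its \emph{value} is $f_1*\cdots*f_j$ and its \emph{cost} is
\[
2^{-j(j+k)}\,\|f_1\|_{r_1}\cdots\|f_j\|_{r_j}.
\]
For $f\in\LL$ let $N_k(f)$ be the infimum of the total costs of the finite families of $k$-monomials whose values add up to $f$. This is clearly a seminorm.

\begin{lemma}\label{lem:scale}
For all $f,g\in\LL$ and $k\geq1$,
\begin{gather}
\Gamma_k^{-1}\|f\|_{2^k}\leq N_k(f)\leq2^{-k-1}\|f\|_{2^k},\label{eq:equiv}\\
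N_k(f*g)\leq N_{k+1}(f)\,N_{k+1}(g).\label{eq:shift}
\end{gather}
\end{lemma}
\begin{proof}
The upper bound in \eqref{eq:equiv} comes from the monomial with the single factor $f$ and the exponent $2^k$. For the lower bound, take a $k$-monomial and put $1/r:=\sum_i1/r_i$, so that $r\geq2^k$. Since $S$ is a probability space, \eqref{eq:small} gives
\[
\|f_1*\cdots*f_j\|_{2^k}\leq\|f_1*\cdots*f_j\|_r\leq c_j\prod_i\|f_i\|_{r_i}.
\]
The right-hand side is at most $\Gamma_k$ times the cost, and it remains to sum over the family.

Now concatenate two $(k+1)$-monomials with $i$ and $j$ factors. The reciprocals of the exponents add up to at most $2^{-k}$, so the result is a $k$-monomial, whose value is the product of the two values. Because $2ij\geq i+j$, we have
\[
(i+j)(i+j+k)\geq i(i+k+1)+j(j+k+1).
\]
Its cost is thus at most the product of the two costs. Expanding the product of a decomposition of $f$ and a decomposition of $g$ gives \eqref{eq:shift}.
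\end{proof}

For $f\in\LL$ define
\[
\|f\|:=\Big(\sum_{k\geq1}N_k(f)^2\Big)^{1/2}\in[0,\infty].
\]
By \eqref{eq:equiv}, $\|f\|\leq\sum_k2^{-k-1}\|f\|_{2^k}$, which is finite for $f\in L^\infty$. Let $R$ be the closure of $L^\infty$ in the normed space $\mathcal{R}:=\{\,f\in\LL\colon\|f\|<\infty\,\}$.

\begin{proposition}\label{prop:reflexive}
$(R,*)$ is a reflexive commutative Banach algebra in which $E$ is dense. It is generated by $t$.
\end{proposition}
\begin{proof}
By \eqref{eq:equiv}, $N_k$ extends to an equivalent norm on $L^{2^k}$. Call $X_k$ the resulting reflexive space. The map $f\mapsto(f,f,\dots)$ is an isometry from $\mathcal{R}$ onto the set of those $(f_k)_k$ in the $\ell^2$-sum of the $X_k$ whose coordinates all coincide almost everywhere. This subspace is closed, because each inclusion $X_k\to L^2$ is continuous. An $\ell^2$-sum of reflexive spaces is reflexive. Hence $\mathcal{R}$ and its closed subspace $R$ are reflexive Banach spaces.

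By \eqref{eq:shift},
\[
\|f*g\|^2\leq\sum_kN_{k+1}(f)^2N_{k+1}(g)^2\leq\|f\|^2\|g\|^2.
\]
So $\mathcal{R}$ is a Banach algebra, and $R$ is the closure of a subalgebra.

Let $f\in L^\infty$, and take a uniformly bounded sequence $(y_m)_m$ in $E$ which converges to $f$ in each $L^q$, $q<\infty$. Then $\|f-y_m\|\leq\sum_k2^{-k-1}\|f-y_m\|_{2^k}\to0$ by dominated convergence. Thus $E$ is dense in $R$.

Finally let $t^{*j}$ be the $j$-th power of $t$ for $*$. We have $\|t_{n,j}\|_\infty\leq1$ by (a), and
\[
t^{*(j+1)}-t_{n,j+1}=t*(t^{*j}-t_{n,j})+\big(t*t_{n,j}-\widetilde\mu_n(t,t_{n,j})\big).
\]
With \eqref{eq:close} and \eqref{eq:small} this gives $\|t^{*j}-t_{n,j}\|_\infty\leq j\delta_n$ by induction. According to (d) and (b), each $y\in E_n$ with $\|y\|_\infty\leq1$ is then within $K_n\delta_n\leq2^{-n}$ of a polynomial in $t$ without constant term. This holds in the norm $\|\cdot\|_\infty$, and so also in $R$. Since a given element of $E$ lies in $E_n$ for all large $n$, the element $t$ generates $R$.
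\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
$R$ is an infinite-dimensional, singly generated, reflexive, commutative radical Banach algebra, and $R*f$ is dense in $R$ for every non-zero $f\in R$. In particular $R$ has no non-trivial closed ideal.
\end{theorem}
\begin{proof}
The algebra $R$ contains every $E_n$, so it is infinite-dimensional. In view of Proposition~\ref{prop:reflexive}, the density statement will follow if, given $f\in R$ with $\|f\|=1$, $y\in E$ with $\|y\|_\infty\leq1$, and $\varepsilon>0$, we find $p\in L^\infty$ with $\|p*f-y\|<2\varepsilon$.

By dominated convergence there is $\beta\in\{\frac12,\frac13,\dots\}$ such that
\[
\sum_{k\geq1}2^{-k-1}(2\beta)^{2^{-k}}<\varepsilon.
\]
This value is taken infinitely often by $(\beta_n)_n$. So we may choose $n>2/\varepsilon$ and $p$ as in Proposition~\ref{prop:division}. The norms $N_k(p*f-y)$ are estimated in two ranges.

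Let $k\leq k_n$. By \eqref{eq:equiv}, $\|f\|_{2^k}\leq\Gamma_kN_k(f)\leq\Gamma_{k_n}$, and so $K_n\delta_n\|f\|_{2^k}\leq2^{-n}\leq1/n$ by (b). Proposition~\ref{prop:division} and \eqref{eq:equiv} now give
\[
N_k(p*f-y)\leq2^{-k-1}\Big((2\beta)^{2^{-k}}+\frac2n\Big).
\]
The sum of these terms is less than $\varepsilon+1/n$.

Let $k>k_n$. By \eqref{eq:shift} and \eqref{eq:equiv},
\[
N_k(p*f-y)\leq N_{k+1}(p)N_{k+1}(f)+N_k(y)\leq2^{-k-2}K_n+2^{-k-1}\leq2^{-k}K_n.
\]
The sum of these terms is at most $2^{-k_n}K_n$, which is at most $1/n$ by (e).

Altogether $\|p*f-y\|\leq\sum_kN_k(p*f-y)<\varepsilon+2/n<2\varepsilon$. Hence $R*f$ is dense, and every non-zero closed ideal is equal to $R$. The kernel of a non-zero character would be a non-trivial closed ideal, so $R$ is radical.
\end{proof}

\section{Some direct consequences}\label{sec:cons}

\subsection{Frobenius forms}

Call a continuous functional $\phi$ on a Banach algebra a \emph{Frobenius form} when the associative bilinear form $(a,b)\mapsto\phi(ab)$ is non-degenerate. A non-zero finite-dimensional algebra on which every non-zero functional is a Frobenius form is a field, and so is $\C$. This does not extend to reflexive algebras.

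\begin{corollary}
$R$ has no zero divisors, and every non-zero $\phi\in R^*$ is a Frobenius form. For such a $\phi$, the module map $R\to R^*$, $f\mapsto\phi(f*\cdot)$, is injective with dense range. The dual module $R^*$ has no non-trivial closed submodule.
\end{corollary}
\begin{proof}
Suppose $f*g=0$ with $g\neq0$. Then $f$ annihilates the dense set $R*g$, so $R*f=(0)$ and $f=0$. If $f\neq0$, then $\phi$ cannot vanish on the dense set $R*f$. Thus $\phi$ is a Frobenius form, and the module map is injective with non-zero range. By reflexivity a closed submodule of $R^*$ is the annihilator of a closed ideal of $R$, so it is $(0)$ or $R^*$. This applies in particular to the closure of the range.
\end{proof}

\subsection{Weak compactness and unital algebras}

Lomonosov's theorem~\cite{Lomonosov} states that a non-zero compact operator on an infinite-dimensional complex Banach space has a non-trivial closed subspace which is invariant under its whole commutant. When the operator is a multiplication in a commutative Banach algebra, this subspace is an ideal. Since $R$ is reflexive and has no zero divisors, we obtain the following.

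\begin{corollary}
Multiplication by any non-zero element of $R$ is weakly compact but not compact. An infinite-dimensional commutative Banach algebra with a non-zero weakly compact multiplication operator need not have a non-trivial closed ideal.
\end{corollary}

\begin{corollary}
The unitization $\C\oplus R$ is an infinite-dimensional reflexive Banach algebra with exactly one non-trivial closed ideal, namely $R$. This ideal is the only non-trivial closed invariant subspace of multiplication by $t$ on $\C\oplus R$.
\end{corollary}
\begin{proof}
As $R$ is radical, it is the only maximal ideal of $\C\oplus R$. Every proper closed ideal is therefore a closed ideal of $R$. Since $t$ generates $R$, a closed subspace invariant under multiplication by $t$ is an ideal.
\end{proof}

\begin{remark}
Inequality~\eqref{eq:shift} doubles the exponent, so the proof needs exponents which tend to infinity. We make no claim about algebras whose underlying space is uniformly convex.
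\end{remark}

\section{Epilogue: back to Hilbert spaces}\label{sec:epilogue}

Reflexivity and Frobenius forms produce no ideals. By contrast, one metric condition on a Hilbert space yields the whole structure theorem, without any assumption of Frobenius type. Here $\otimes$ is the Hilbert tensor product, and associativity constraints are omitted. For unital algebras in $C^*$-categories the redundancy of the Frobenius relation goes back to Longo and Roberts~\cite{LR}. The argument below uses commutativity in place of a unit.

\begin{theorem}\label{thm:special}
Let $H$ be a Hilbert space and let $\mu\colon H\otimes H\to H$ be a bounded, commutative and associative multiplication with $\mu\mu^\dagger=id$. Then
\[
\mu^\dagger\mu=(id\otimes\mu)(\mu^\dagger\otimes id)=(\mu\otimes id)(id\otimes\mu^\dagger).
\]
Consequently $(H,\mu)$ is semisimple, and $H$ has an orthonormal basis $(e_i)_i$ such that $\mu^\dagger e_i=e_i\otimes e_i$ for all $i$.
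\end{theorem}
\begin{proof}
Put $\Delta:=\mu^\dagger$ and $T:=(id\otimes\mu)(\Delta\otimes id)$, which is a contraction. By associativity, coassociativity and $\mu\Delta=id$,
\begin{align*}
T^2&=(id\otimes\mu)(id\otimes id\otimes\mu)(\Delta\otimes id\otimes id)(\Delta\otimes id)\\
&=(id\otimes\mu)(id\otimes\mu\otimes id)(id\otimes\Delta\otimes id)(\Delta\otimes id)=T.
\end{align*}
An idempotent contraction on a Hilbert space is self-adjoint, so $T=T^\dagger=(\mu\otimes id)(id\otimes\Delta)$. If $M_a$ denotes multiplication by $a$, this reads
\begin{equation}\label{eq:weak}
(id\otimes M_b)\Delta a=(M_a\otimes id)\Delta b\qquad(a,b\in H).
\end{equation}

Let $A$ be the annihilator of $H$. Suppose that $\xi\in H\otimes H$ satisfies $(id\otimes M_b)\xi=0$ for all $b$. Expanding $\xi$ in an orthonormal basis of the first factor shows that $\xi\in H\otimes A$, whence $\mu\xi=0$. If $a\in A$, then \eqref{eq:weak} shows that $\Delta a$ is such a tensor, and so $a=\mu\Delta a=0$. Thus $A=(0)$, and every such $\xi$ is zero.

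Applying \eqref{eq:weak} twice, we get for all $a,b,c\in H$
\[
(id\otimes M_b)\Delta(ca)=(M_cM_a\otimes id)\Delta b=(id\otimes M_b)(M_c\otimes id)\Delta a.
\]
By the previous paragraph $\Delta(ca)=(M_c\otimes id)\Delta a$, that is, $\Delta\mu=T^\dagger=T$. This is the Frobenius relation.

It is proved in~\cite[Sections~4 and~5]{Poinsot} that a commutative Hilbertian Frobenius algebra with $\mu\mu^\dagger=id$ is semisimple, and that its non-zero elements $e$ with $\mu^\dagger e=e\otimes e$ form an orthonormal basis. This gives the last assertion.
\end{proof}

\end{document}
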